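\documentclass[reqno,10pt,a4paper]{amsart}

\usepackage{amssymb,geometry,enumitem}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}
\newtheorem*{result}{Theorem}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\fuse}{\boxtimes}
\newcommand{\del}{\partial}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\wt}{wt}

\begin{document}

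\title{Composition Series and Duality in Logarithmic Conformal Field Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The natural setting for fusion in a logarithmic conformal field theory is the category of $C_1$-cofinite modules. This category is braided monoidal for every vertex operator algebra, but its objects have been known to have finite length only in examples or under further hypotheses. We prove that every $C_1$-cofinite module $M$ over any simple self-contragredient vertex operator algebra has finite length, and that the length is at most $\dim M/C_1(M)$. The bound is sharp. For these algebras, this settles a conjecture of Creutzig and Yang. The proof shows that fusion has no zero divisors and then counts the braid group representations in the fusion powers of $M$.

We deduce that the $C_1$-cofinite modules form an abelian ribbon category as soon as the irreducible ones have $C_1$-cofinite contragredients. As an application, we obtain ribbon categories at every non-critical level for the simple affine vertex superalgebras and for the simple W-algebras of even nilpotent elements, as well as for every simple quotient of the two-parameter $\cW_\infty$-algebra.

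\vspace*{2mm}
\noindent MSC: 17B69, 18M15, 81T40

\noindent Keywords: Logarithmic conformal field theory, vertex algebras, tensor categories
\end{abstract}

\maketitle

\section{Introduction}

Affine superalgebras, affine algebras and W-algebras at fractional levels, and kernels of screening operators all give rise to logarithmic conformal field theories. In \cite{CRW}, Creutzig, Ridout and Wood pointed to the similarity between the representation theories of the smallest members of these families. They accounted for part of it by realising the singlet algebras $\cM(p)$ as Heisenberg cosets. The common structure has since become clear. The singlet algebras \cite{CMY1}, $\widehat{\mathfrak{gl}}(1|1)$ \cite{CMY2} and $\widehat{\mathfrak{sl}}(2)$ at admissible levels \cite{CMY3,NORW} each have a ribbon category of modules. It is neither finite nor semisimple, but all of its objects have finite length. The proofs depend on detailed knowledge of the modules, which is rarely available in higher rank.

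Here we look for a general reason behind this structure. The relevant finiteness condition goes back to Nahm \cite{N}.

\begin{defn}
Let $M$ be a module over a vertex operator algebra $V$. Let $C_1(M)$ be the span of the vectors $v_{(-1)}m$, where $m\in M$ and $v\in V$ has positive conformal weight. The module is \emph{$C_1$-cofinite} if
\[
q(M)=\dim M/C_1(M)
\]
is finite. We denote the category of $C_1$-cofinite modules by $\cC$.
\end{defn}

\noindent Huang \cite{H2} has shown that $\cC$ is always a braided monoidal category. However, $M\mapsto M/C_1(M)$ is not an exact functor, so the definition gives no direct control over submodules. In particular, it does not say whether the fusion product of two irreducible modules has a composition series. Following \cite{CMR}, Creutzig and Yang \cite[Conj.~3.3.1]{CY} conjectured that $\cC$ coincides with the category of finite length modules whenever all irreducible ordinary modules are $C_1$-cofinite. The best general result that we know of is the recent theorem of McRae \cite{McR}, which builds on work of Etingof and Penneys \cite{EP}. It states that if $V$ is simple and self-contragredient, and if the whole of $\cC$ is assumed to be closed under contragredients, then $\cC$ is a locally finite abelian ribbon category.

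Our main result needs no assumption on the modules at all.

\begin{result}
Let $V$ be a simple self-contragredient vertex operator algebra. Then every $C_1$-cofinite module $M$ has a composition series, and
\[
\operatorname{length}(M)\leq \dim M/C_1(M).
\]
\end{result}

\noindent The algebra need not be finitely generated and may have continuous families of irreducible modules. The theorem implies the Creutzig--Yang conjecture for these algebras. Simplicity is necessary for the bound, because $q(V)=1$ for every $V$ of CFT type. Our second result reduces McRae's hypothesis to a statement about irreducible modules.

\begin{result}
Let $V$ be as above, and suppose that the contragredient of every \emph{irreducible} $C_1$-cofinite module is $C_1$-cofinite. Then $\cC$ is closed under submodules and contragredients, and is a locally finite abelian ribbon category.
\end{result}

\noindent We do not know whether the remaining hypothesis always holds. It can, however, be checked on Zhu's algebra without classifying any modules. In this way, we obtain:

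\begin{result}
The $C_1$-cofinite modules form a locally finite abelian ribbon category for
\begin{enumerate}[label=(\roman*)]
\item the simple affine vertex superalgebra of any basic classical Lie superalgebra at any non-critical level;
\item the simple W-algebra $\cW_k(\g,f)$, for any simple Lie algebra $\g$, any even nilpotent element $f$ and any non-critical level $k$;
\item every simple quotient of the two-parameter algebra $\cW(c,\lambda)$ of \cite{Lin}.
\end{enumerate}
\end{result}

\noindent Earlier results in these families cover $\widehat{\mathfrak{gl}}(1|1)$ \cite{CMY2}, superalgebras at boundary admissible levels \cite{LW}, affine Lie algebras, Virasoro algebras and $C_2$-cofinite algebras (see \cite{McR} and its references), and, in part, simply-laced W-algebras at irrational levels \cite{CDN}.

The proof of the main theorem has two steps. We first show that fusion has no zero divisors: two non-zero submodules, which need not be $C_1$-cofinite, always have a non-zero product. This uses differential equations in the manner of Huang \cite{H1}, but for four-point functions in which only two of the insertions are $C_1$-cofinite. A chain of $k$ submodules of $M$ then forces the number of summands of $M^{\fuse n}$ to grow at least like $k^n$, whereas Nahm's inequality bounds this number by $q(M)^n$. The idea of playing braids off against the growth of tensor powers is taken from \cite{EP,McR}. The growth of the number of summands was studied for classical representation categories in \cite{COT}.

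The article has three further sections. Section \ref{sec:Fusion} collects what we need about fusion. The two general theorems are proven in Section \ref{sec:Main}, and Section \ref{sec:App} contains the applications.

\section{$C_1$-cofinite modules and their fusion} \label{sec:Fusion}

\subsection{Conventions}

In Sections \ref{sec:Fusion} and \ref{sec:Main}, $V$ is a simple $\ZZ$-graded vertex operator algebra over $\CC$ that is isomorphic to its contragredient module $V'$. We write $Y(v,z)=\sum_n v_{(n)}z^{-n-1}$. A \emph{generalised module} is a weak module that is the direct sum of its generalised $L_0$-eigenspaces. It is \emph{lower bounded} if the real parts of its conformal weights are bounded below. A \emph{module} is a lower bounded generalised module whose generalised eigenspaces are finite-dimensional. If $m$ is homogeneous, then its \emph{degree} $|m|$ is the integer part of the real part of $\wt m$. Intertwining operators may be logarithmic.

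The following facts are immediate from the definitions. The category $\cC$ is closed under quotients and extensions. The function $q$ is additive on direct sums and positive on non-zero modules. A lower bounded generalised module $M$ is spanned by products of modes $v_{(-1)}$, with $\wt v>0$, acting on any graded complement of $C_1(M)$. If $q(M)<\infty$, then $M$ is therefore a finitely generated module with finite-dimensional subspaces in each degree. Morphism spaces in $\cC$ are thus finite-dimensional.

Let $f(t)$ be a rational function with Laurent expansion $\sum_n f_n(t-a)^n$ at a finite point $a$. We write
\[
v_a[f]=\sum_n f_nv_{(n)}.
\]
We define $v_\infty[f]$ in the same way from the expansion $\sum_nf_nt^n$ at infinity. Its transpose acts on contragredient modules.

\subsection{Fusion products}

Let $X,Y\in\cC$. For $v\in V$ and $g\in\CC[\tau^{\pm1},(\tau-1)^{-1}]$, define an operator on $X\otimes Y$ by
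\[
v\{g\}=v_1[g]\otimes 1+1\otimes v_0[g].
\]
Let $\cQ$ be the quotient of $X\otimes Y$ by the images of all $v\{g\}$ with $\wt v>0$ and $g(\infty)=0$.

\begin{lemma}[Nahm \cite{N}, Miyamoto \cite{Mi}] \label{lem:Nahm}
We have $\dim\cQ\leq q(X)q(Y)$. If a lower bounded generalised module $W$ is spanned by the coefficients of an intertwining operator $\cY$ of type $\binom{W}{X\,Y}$, then $W\in\cC$ and $q(W)\leq q(X)q(Y)$.
\end{lemma}

\begin{proof}
Up to terms of smaller total degree,
\begin{equation} \label{eq:Nahm}
v\{(\tau-1)^{-1}\}(x\otimes y)=v_{(-1)}x\otimes y,\qquad v\{\tau^{-1}\}(x\otimes y)=x\otimes v_{(-1)}y.
\end{equation}
The first claim follows by induction on the total degree. Let $\theta$ be an element of the graded dual of $W$ that vanishes on $C_1(W)$. By the Jacobi identity, $x\otimes y\mapsto\theta(\cY(x,1)y)$ descends to $\cQ$. If this functional vanishes, then so do all the derivatives of $\theta(\cY(x,z)y)$ at $z=1$, and hence $\theta=0$. Thus $q(W)\leq\dim\cQ$.
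\end{proof}

\begin{prop}[Huang \cite{H2}] \label{prop:Huang}
The category $\cC$ carries the braided monoidal structure of \cite{HLZ}, with unit $V$.
\end{prop}

\noindent Explicitly, $X\fuse Y$ is spanned by the coefficients of an intertwining operator $\cY_\fuse$, through which every intertwining operator from $X$ and $Y$ to an object of $\cC$ factors uniquely. The unit constraint $V\fuse Y\to Y$ is induced by the vertex operator of $Y$. The braiding takes $\cY_\fuse(x,z)y$ to $e^{zL_{-1}}\cY_\fuse(y,e^{\pi i}z)x$. The associator identifies
\begin{equation} \label{eq:assoc}
\cY_\fuse(x,z_1)\cY_\fuse(y,z_2)w\qquad\text{with}\qquad \cY_\fuse\bigl(\cY_\fuse(x,z_1-z_2)y,z_2\bigr)w
\end{equation}
for $z_1>z_2>z_1-z_2>0$, where the matrix elements of both series converge absolutely.

If $X$ is any module, then skew-symmetry, the adjoint construction and $V'\cong V$ turn the vertex operator of $X$ into an intertwining operator $\cE$ of type $\binom{V}{X\,X'}$ \cite[Part II]{HLZ}. Its restriction to $A\otimes X'$ is non-zero for every non-zero submodule $A\subseteq X$. When $X$, $X'$ and $M$ belong to $\cC$, the same symmetries give
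\begin{equation} \label{eq:dual}
\Hom(M,X)\cong\Hom(X'\fuse M,V).
\end{equation}
If $\cC$ is closed under contragredients, then it is a pivotal braided r-category whose duality functor is the contragredient functor \cite[Thm.~2.12]{ALSW}. We shall use this notion only through the following result.

\begin{prop}[McRae {\cite[Thm.~1.1]{McR}}] \label{prop:McRae}
Let $X$ be an object of a linear abelian pivotal braided r-category with simple unit $\vac$ and duality functor $D$. If $\dim\Hom((DX)^{\otimes n}\otimes X^{\otimes n},\vac)<n!$ for some $n\geq1$, then $X$ is rigid with dual $DX$.
\end{prop}

\subsection{Products of submodules}

Submodules of objects of $\cC$ are not known to belong to $\cC$, so Proposition \ref{prop:Huang} does not allow us to fuse them. The following substitute will suffice.

\begin{defn}
Let $X,Y\in\cC$ and let $A\subseteq X$ and $B\subseteq Y$ be arbitrary submodules. Their \emph{product} $A\cdot B$ is the submodule of $X\fuse Y$ spanned by the coefficients of $\cY_\fuse(a,z)b$, with $a\in A$ and $b\in B$.
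\end{defn}

\begin{lemma} \label{lem:prod}
We have $X\cdot Y=X\fuse Y$, and $(\phi\fuse\psi)(A\cdot B)=\phi(A)\cdot\psi(B)$ for morphisms $\phi$ and $\psi$ of $\cC$. The unit constraint, braiding and associator identify $V\cdot A$ with $A$, $A\cdot B$ with $B\cdot A$, and $A\cdot(B\cdot C)$ with $(A\cdot B)\cdot C$, respectively.
\end{lemma}

\begin{proof}
Only the last statement is not immediate from the description above. An element of the graded dual annihilates $A\cdot(B\cdot C)$ precisely when its pairing with the first series in \eqref{eq:assoc} vanishes for all $x\in A$, $y\in B$ and $w\in C$. Likewise, it annihilates $(A\cdot B)\cdot C$ precisely when its pairing with the second series vanishes. The two pairings are expansions of the same analytic function.
\end{proof}

\section{Composition series and duality} \label{sec:Main}

\subsection{Fusion has no zero divisors}

\begin{prop} \label{prop:domain}
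If $X,Y\in\cC$ and $A\subseteq X$ and $B\subseteq Y$ are non-zero submodules, then $A\cdot B\neq0$.
\end{prop}

We prove this by studying four-point functions with $Y$, $X$, $X'$ and $Y'$ inserted at $0$, $z$, $1$ and $\infty$, respectively. The vacuum channel at $z=1$ supplies a non-zero one, and we then pass to $z=0$. Note that nothing is assumed about $X'$ and $Y'$.

Put $P=Y'\otimes X'$ and $R=\CC[z^{\pm1},(z-1)^{-1}]$. For $v\in V$ and $f\in R[t^{\pm1},(t-z)^{-1},(t-1)^{-1}]$, define
\[
v_P[f](y'\otimes x')=y'\otimes v_1[f]x'-\bigl(y'\circ v_\infty[f]\bigr)\otimes x'.
\]
Let $\cN$ be the quotient of $R\otimes P\otimes X\otimes Y$ by the relations
\begin{equation} \label{eq:Ward}
v_P[f]c\otimes x\otimes y+c\otimes v_z[f]x\otimes y+c\otimes x\otimes v_0[f]y=0.
\end{equation}
Let $\nabla=\del_z+L_{-1}$, with $L_{-1}$ acting on $X$. The commutator of $\nabla$ with the operator in \eqref{eq:Ward} is the same operator with $f$ replaced by $\del_zf$. Hence $\nabla$ is a connection on $\cN$ and on $\widehat{\cN}=\CC((z))\otimes_R\cN$.

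\begin{lemma} \label{lem:vacuum}
There exist $c\in P$, $a\in A$ and $b\in B$ for which the class $\nu$ of $c\otimes a\otimes b$ in $\widehat{\cN}$ is non-zero.
\end{lemma}

\begin{proof}
Embed $R$ in $\CC((z-1))$ and consider the formal series in $z-1$ and $\log(z-1)$ given by
\[
F(y'\otimes x'\otimes x\otimes y)=\bigl\langle y',Y\bigl(\cE(x,z-1)x',1\bigr)y\bigr\rangle.
\]
We claim that $F$ respects \eqref{eq:Ward}. Expand $f=\sum_j(z-1)^jf_j(t)$, with $f_j\in\CC[t^{\pm1},(t-1)^{-1}]$. By the Jacobi identity for $\cE$, the contributions from $z$ and $1$ combine into the action of $\sum_j(z-1)^jv_1[f_j]$ on $\cE(x,z-1)x'$. By the Jacobi identity for $Y$, this cancels the contributions from $0$ and $\infty$. So $F$ is an $R$-linear map from $\cN$ to a vector space over $\CC((z-1))$.

The coefficients of $\cE(a,z-1)x'$, with $a\in A$ and $x'\in X'$, span a non-zero submodule of $V$. Since $V$ is simple, the vacuum lies in their span. Choose $b\in B$ and $y'\in Y'$ with $\langle y',b\rangle\neq0$. Then $F(y'\otimes x'\otimes a\otimes b)\neq0$ for some $x'$ and $a$. The corresponding element of $\cN$ is not $R$-torsion, so it survives in $\widehat{\cN}$.
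\end{proof}

For homogeneous $x$ and $y$, let $[c;x\otimes y]\in\widehat{\cN}$ be the class of $z^{|x|+|y|}c\otimes x\otimes y$, and extend this notation linearly. Let $P_N\subseteq P$ be the finite-dimensional span of the $y'\otimes x'$ with $|y'|,|x'|\leq N$. Let $\Lambda_N$ be the $\CC[[z]]$-span of the $[c;x\otimes y]$ with $c\in P_N$ and with $x$ and $y$ arbitrary. The essential point in the next lemma is the uniformity in $N$.

\begin{lemma} \label{lem:lattice}
Each $\Lambda_N$ is finitely generated over $\CC[[z]]$ and is preserved by $z\nabla$. There is a non-zero polynomial $p$, independent of $N$, such that $p(z\nabla)\Lambda_N\subseteq z\Lambda_N$.
\end{lemma}

\begin{proof}
Let $v$ have weight $\Delta\geq1$ and let $g$ be $\tau^{-n}$ or $(\tau-1)^{-n}$, with $n\geq1$. We apply \eqref{eq:Ward} with
\[
f(t)=z^{\Delta-1}g(t/z)(1-t)^{\Delta-1}.
\]
As $v_{(m)}$ changes degrees by $\Delta-m-1$, the result is
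\begin{equation} \label{eq:reduce}
\sum_{j=0}^{\Delta-1}\binom{\Delta-1}{j}(-z)^j\bigl[c;v\{\tau^jg\}(x\otimes y)\bigr]=-\bigl[v_P[f]c;x\otimes y\bigr].
\end{equation}
The function $f$ vanishes to order $\Delta-1$ at $t=1$ and is $O(t^{\Delta-2})$ at infinity. So $v_P[f]$ raises the degree of neither $x'$ nor $y'$. Moreover, the expansion coefficients of $f$ at these two points lie in $z\CC[[z]]$. Thus $v_P[f]P_N\subseteq z\CC[[z]]\otimes P_N$.

Take $n=1$. As in \eqref{eq:Nahm}, the terms of greatest total degree in \eqref{eq:reduce} are $[c;x\otimes v_{(-1)}y]$ for the first choice of $g$, and $(1-z)^{\Delta-1}[c;v_{(-1)}x\otimes y]$ for the second. By induction on the total degree, $\Lambda_N$ is generated by the $[c;x\otimes y]$ with $x$ and $y$ in fixed graded complements of $C_1(X)$ and $C_1(Y)$. This proves finite generation.

Next, we have $z\nabla[c;x\otimes y]=[c;D(x\otimes y)]$, where
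\[
D(x\otimes y)=(|x|+|y|)\,x\otimes y+L_{-1}x\otimes y.
\]
So $z\nabla$ preserves $\Lambda_N$. From $[L_{-1},v_{(m)}]=-mv_{(m-1)}$, we get
\[
\bigl[D,v\{g\}\bigr]=v\{(\Delta-1)g-\tau\del_\tau g\}.
\]
Hence $D$ acts on the finite-dimensional space $\cQ$. Let $p$ be its characteristic polynomial there. Reducing \eqref{eq:reduce} modulo $z$ shows that $\Lambda_N/z\Lambda_N$ is a quotient of $P_N\otimes\cQ$, with $z\nabla$ induced by $1\otimes D$. It is therefore annihilated by $p(z\nabla)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:domain}]
By Lemma \ref{lem:lattice}, $\widehat{\cN}$ is the increasing union of the finite-dimensional regular singular differential modules $\Lambda_N[z^{-1}]$. By a \emph{solution}, we mean a $\CC((z))$-linear map to
\[
\cS=\bigoplus_{\alpha\in\CC/\ZZ}z^\alpha\,\CC((z))[\log z]
\]
that intertwines $\nabla$ and $\del_z$. A regular singular module of dimension $r$ has an $r$-dimensional space of solutions, and these separate its elements. Comparing dimensions shows that every solution of a submodule extends to the whole module. Extending step by step, we obtain a solution $s\colon\widehat{\cN}\to\cS$ with $s(\nu)\neq0$.

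Since $p(z\del_z)s(\Lambda_N)\subseteq z\,s(\Lambda_N)$, the least exponent of $z$ that occurs in $s(\Lambda_N)$, in any given class modulo $\ZZ$, is a root of $p$. Iterating Lemma \ref{lem:lattice} gives
\[
p(z\nabla-m)\cdots p(z\nabla-1)p(z\nabla)\Lambda_N\subseteq z^{m+1}\Lambda_N.
\]
Taking $m$ large shows that the powers of $\log z$ in $s(\Lambda_N)$ are smaller than $\deg p$. Both bounds are independent of $N$. We may therefore define a lower truncated series with coefficients in the full dual $P^*$ by
\[
\bigl\langle\cY(x,z)y,c\bigr\rangle=s(c\otimes x\otimes y).
\]
It satisfies $\cY(L_{-1}x,z)=\del_z\cY(x,z)$. Let $W\subseteq P^*$ be the span of its coefficients, for all $x$ and $y$.

Let $v_{(m)}$ act on $P^*$ by $\lambda\mapsto-\lambda\circ v_P[t^m]$. With $f=t^m(t-z)^n$, the relation \eqref{eq:Ward} becomes
\begin{equation} \label{eq:Jacobi}
\sum_{j\geq0}\binom{n}{j}(-z)^jv_{(m+n-j)}\cY(x,z)y=\cY(v_z[f]x,z)y+\cY(x,z)v_0[f]y.
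\end{equation}
This is the Jacobi identity for an intertwining operator. Its case $n=0$ shows that the $v_{(m)}$ preserve $W$ and that the vacuum field acts as the identity. It also shows that the coefficient of $z^\alpha(\log z)^j$ in $\cY(x,z)y$ is a generalised $L_0$-eigenvector of eigenvalue $\alpha+\wt x+\wt y$, and that the $v_{(m)}$ shift eigenvalues in the usual way. If this coefficient is non-zero, then $\alpha+|x|+|y|$ exceeds a root of $p$ by a non-negative integer. So the weights of $W$ are bounded below, and the $Y_W(v,t)=\sum_mv_{(m)}t^{-m-1}$ are fields on $W$.

To see that $W$ is a generalised module, it is enough to check weak associativity \cite[Thm.~4.4.5]{LL}. For large $n$, \eqref{eq:Jacobi} reads
\[
(t-z)^nY_W(v,t)\cY(x,z)=(t-z)^n\cY(x,z)Y(v,t).
\]
Given $u,v\in V$ and $y\in Y$, choose $l$ so that
\[
K=(t_0+t_2)^l\bigl(Y(u,t_0+t_2)Y(v,t_2)-Y(Y(u,t_0)v,t_2)\bigr)
\]
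annihilates $y$. Let $K_W$ be the same expression formed with $Y_W$. For large $n$, each coefficient of a power of $t_0$ in $(t_0+t_2-z)^nK_W\cY(x,z)y$ is then annihilated by a power of $t_2-z$. Being lower truncated in $z$, it vanishes. By induction on the exponent of $z$, the series $K_Ww$ is annihilated by a power of $t_0+t_2$, for each coefficient $w$ of $\cY(x,z)y$. This is weak associativity.

Lemma \ref{lem:Nahm} now gives $W\in\cC$, so $\cY$ factors through $\cY_\fuse$. As $s(\nu)\neq0$, we have $\cY(a,z)b\neq0$, and hence $\cY_\fuse(a,z)b\neq0$.
\end{proof}

\subsection{The length of a $C_1$-cofinite module}

\begin{thm} \label{thm:length}
Every $X\in\cC$ has finite length, and this length is at most $q(X)$.
\end{thm}

\begin{proof}
Let $0=X_0\subsetneq X_1\subsetneq\dots\subsetneq X_k=X$ be any chain of submodules. We must show that $k\leq q(X)$. Let $n$ be a multiple of $k$. Let $I$ be the set of words $i=(i_1,\dots,i_n)$ in which each of the letters $1,\dots,k$ occurs $n/k$ times. Its cardinality is the largest multinomial coefficient, so
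\begin{equation} \label{eq:multinomial}
|I|\geq k^n/(n+1)^k.
\end{equation}
The braid group $B_n$ acts on $X^{\fuse n}$ by module automorphisms. Let $\mathcal B$ be the image of its group algebra in the finite-dimensional algebra $E=\End(X^{\fuse n})$. We shall bound $\dim\mathcal B/\rad\mathcal B$ from both sides.

\emph{Upper bound.} By Lemma \ref{lem:Nahm}, $X^{\fuse n}$ is a direct sum of at most $q(X)^n$ indecomposable modules. The algebra $E/\rad E$ is a product of matrix algebras whose sizes are the multiplicities of these summands. As $\mathcal B\cap\rad E$ is a nilpotent ideal of $\mathcal B$, we get
\begin{equation} \label{eq:upper}
\dim\mathcal B/\rad\mathcal B\leq\dim E/\rad E\leq q(X)^{2n}.
\end{equation}

\emph{Lower bound.} For $i\in I$, define a submodule and a morphism of $\cC$ by
\[
A_i=X_{i_1}\cdots X_{i_n}\subseteq X^{\fuse n},\qquad
\pi_i\colon X^{\fuse n}\longrightarrow(X/X_{i_1-1})\fuse\dots\fuse(X/X_{i_n-1}).
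\]
By Lemma \ref{lem:prod}, $\pi_i(A_i)$ is the product of the non-zero submodules $X_{i_a}/X_{i_a-1}$. It is non-zero by Proposition \ref{prop:domain}. If $j\in I$ differs from $i$, then $j_a>i_a$ for some $a$, because the letters of both words have the same sum. In this case $\pi_j(A_i)=0$.

Let $T$ be the image of $\sum_iA_i$ in $X^{\fuse n}/\bigcap_j\ker\pi_j$, and let $T_i$ be the image of $A_i$. We have just shown that $T=\bigoplus_{i\in I}T_i$ and that every $T_i$ is non-zero. By Lemma \ref{lem:prod} and the naturality of the braiding, $B_n$ permutes the $A_i$ and the $\ker\pi_i$ through the transitive action of the symmetric group on $I$. So $T$ is a $\mathcal B$-module on which $B_n$ permutes the summands transitively.

Fix $i\in I$ and let $H\subseteq B_n$ be its stabiliser. Since $\mathcal B$ is finite-dimensional, $T_i$ contains a finite-dimensional irreducible representation $U$ of $H$. The $\mathcal B$-submodule $M$ generated by $U$ is the induced representation, so $\dim M=|I|\dim U$. The pure braid group is normal in $H$, so it acts semisimply on $U$ by Clifford's theorem. As it is also normal in $B_n$, it acts semisimply on $M$. It has finite index, so averaging shows that $M$ is a semisimple $\mathcal B$-module.

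Suppose that the distinct irreducible constituents of $M$ have dimensions $d_r$ and multiplicities $m_r$. An $H$-orbit in $I$ is determined by the $k\times k$ matrix that counts the positions carrying a given letter in $i$ and a given letter in a word of the orbit. There are thus at most $(n+1)^{k^2}$ orbits, and Mackey's formula gives
\[
\sum_rm_r^2=\dim\End_{B_n}(M)\leq(n+1)^{k^2}(\dim U)^2.
\]
By the Cauchy--Schwarz inequality,
\begin{equation} \label{eq:lower}
\dim\mathcal B/\rad\mathcal B\geq\sum_rd_r^2\geq\frac{(\dim M)^2}{\sum_rm_r^2}\geq\frac{|I|^2}{(n+1)^{k^2}}.
\end{equation}

Together, \eqref{eq:multinomial}, \eqref{eq:upper} and \eqref{eq:lower} give $k^{2n}\leq(n+1)^{k^2+2k}q(X)^{2n}$. Letting $n\to\infty$, we conclude that $k\leq q(X)$.
\end{proof}

\noindent The bound is attained for every value of $q$. Indeed, the Heisenberg module induced from a Jordan block of size $r$ for the zero mode has length $r$ and $q=r$.

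\begin{cor} \label{cor:CY}
\begin{enumerate}[label=(\roman*)]
\item If $X,Y\in\cC$, then $X\fuse Y$ has length at most $q(X)q(Y)$.
\item If all irreducible modules are $C_1$-cofinite, then $\cC$ is the category of modules of finite length.
\item Every object of $\cC$ is compact in the category of generalised modules that are unions of $C_1$-cofinite submodules.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) follows from Lemma \ref{lem:Nahm}, and (ii) from the closure of $\cC$ under extensions. The category in (iii) is a full subcategory of the category of unions of finite length modules, and is closed under filtered colimits there. In the latter category, which is locally noetherian, every object of finite length is compact.
\end{proof}

\noindent Part (ii) is the Creutzig--Yang conjecture for $V$. The compactness in (iii) was left open in \cite{MN}.

\subsection{Submodules and duals}

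A composition series alone does not make $\cC$ abelian, since only its top factor is obviously $C_1$-cofinite. The next lemma reaches the other factors by a counting argument of the type used in \cite{EP,McR}.

\begin{lemma} \label{lem:sub}
Let $\pi\colon X\to Z$ be a surjection in $\cC$ with non-zero kernel $S$, and suppose that $Z'\in\cC$. Then $S$ contains a non-zero $C_1$-cofinite submodule.
\end{lemma}

\begin{proof}
Suppose that it does not. As $\cC$ is closed under quotients, composition with $\pi$ is then an injection $\Hom(M,X)\to\Hom(M,Z)$, for every $M\in\cC$. Put
\[
H_n=\Hom\bigl((Z')^{\fuse n}\fuse Z^{\fuse n},V\bigr).
\]
Since $V$ is simple, Theorem \ref{thm:length} and Lemma \ref{lem:Nahm} give
\begin{equation} \label{eq:moderate}
\dim H_n\leq\bigl(q(Z')q(Z)\bigr)^n.
\end{equation}
For $\phi\in H_{n-1}$, put $\widetilde\phi=\phi\circ(\id\fuse\pi^{\fuse(n-1)})$. This morphism is surjective whenever $\phi\neq0$. For $1\leq j\leq n$, choose a braid $\beta_j\in B_n$ that takes the $j$-th strand to the last position. Define
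\[
G\colon H_{n-1}^{\oplus n}\longrightarrow\Hom\bigl((Z')^{\fuse(n-1)}\fuse X^{\fuse n},X\bigr),\qquad
G(\phi_1,\dots,\phi_n)=\sum_{j=1}^n(\widetilde\phi_j\fuse\id_X)\circ(\id\fuse\beta_j).
\]
Restrict this sum to the submodule $Z'\cdots Z'\cdot X\cdots S\cdots X$, in which $S$ replaces the $j$-th copy of $X$. By Lemma \ref{lem:prod}, every term but the $j$-th vanishes there, because it applies $\pi$ to $S$. If $\phi_j\neq0$, then the $j$-th term has image $V\cdot S=S\neq0$. So $G$ is injective, and it remains so after composing with $\pi$.

By naturality, $\pi\circ G(\phi_1,\dots,\phi_n)$ factors through the surjection $\id\fuse\pi^{\fuse n}$. Using \eqref{eq:dual}, we obtain an injection
\[
H_{n-1}^{\oplus n}\longrightarrow\Hom\bigl((Z')^{\fuse(n-1)}\fuse Z^{\fuse n},Z\bigr)\cong H_n.
\]
As $H_0=\CC$, this gives $\dim H_n\geq n!$ for all $n$, contradicting \eqref{eq:moderate}.
\end{proof}

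\begin{thm} \label{thm:ribbon}
Suppose that $Z'\in\cC$ for every irreducible $Z\in\cC$. Then $\cC$ consists of the modules of finite length whose composition factors are $C_1$-cofinite. It is closed under submodules and contragredients, and is a locally finite abelian ribbon category in which the duals are the contragredients.
\end{thm}

\begin{proof}
Let $X\in\cC$ be reducible. By Theorem \ref{thm:length}, it has finite length. Applying Lemma \ref{lem:sub} to an irreducible quotient of $X$, we find a non-zero proper submodule $A\in\cC$. Both $A$ and $X/A$ belong to $\cC$ and are shorter than $X$. By induction, all the composition factors of $X$ belong to $\cC$. Since $\cC$ is closed under extensions, the first statement follows. Closure under submodules is a consequence, and so is closure under contragredients, by the hypothesis.

Thus $\cC$ is an abelian pivotal braided r-category with simple unit. The estimate \eqref{eq:moderate} now holds for every object $Z$, so Proposition \ref{prop:McRae} shows that $\cC$ is rigid. The twist $e^{2\pi iL_0}$ is compatible with duals because $L_0$ acts on a contragredient module by its transpose.
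\end{proof}

\section{Ribbon categories for affine superalgebras and W-algebras} \label{sec:App}

We now check the hypothesis of Theorem \ref{thm:ribbon} in three families. Recall that a simple vertex operator algebra of CFT type is self-contragredient precisely when $L_1V_1=0$.

\subsection{Affine superalgebras}

In this subsection, $V$ is a simple $\ZZ$-graded vertex operator superalgebra of CFT type that is generated by $\g=V_1$ and satisfies $L_1V_1=0$. The main example is $L_k(\g)$, where $\g$ is basic classical and $k\neq-h^\vee$. Modules are $\ZZ_2$-graded and morphisms are even.

A finitely generated module $X$ is generated by a finite-dimensional graded subspace $U$ that is stable under $\g[t]$, so $X$ is spanned by products of negative modes acting on $U$. The $C_1$-cofinite modules are therefore exactly the finitely generated ones. To apply Proposition \ref{prop:Huang}, we pass to the even subalgebra $V^{\bar0}$.

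\begin{lemma} \label{lem:even}
Every finitely generated $V$-module $X$ is $C_1$-cofinite over $V^{\bar0}$.
\end{lemma}

\begin{proof}
Write $C\subseteq X$ for the subspace $C_1(X)$ formed with $V^{\bar0}$. Filter $X$ by the number of modes of $\g$ applied to $U$. On the associated graded space, the modes supercommute and the non-negative ones act as zero. If $a,b\in\g$ are odd and $m,n\geq1$, then $a_{(-m)}b_{(-n)}$ has the same symbol as the $(-1)$-mode of the even vector $a_{(-m)}b_{(-n)}\vac$. By induction on the filtration, $X/C$ is spanned by $U$ and the vectors $a_{(-n)}u$, with $a\in\g$ odd and $u\in U$. We show that $a_{(-n)}u\in C$ for $n\geq8$.

Let $\varphi$ be a homogeneous functional on $X$ that vanishes on $C$, and let $a\neq0$. The invariant form on $\g$ is non-degenerate, so there is an odd $b\in\g$ with $b_{(1)}a=\vac$. By locality,
\[
\psi(z)=z\,\varphi\bigl(a(z)u\bigr),\qquad
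\Phi(z,y,w)=wyz(w-y)^2(w-z)^2(y-z)^3\,\varphi\bigl(b(w)a(y)a(z)u\bigr)
\]
are polynomials, and $\Phi$ is symmetric in $y$ and $z$. On setting $w=y+\epsilon$, the operator product $(w-y)^2b(w)a(y)$ becomes $1+\sum_{j\geq1}\epsilon^jY(v^j,y)$, where $v^j\in V^{\bar0}$ has weight $j$. As $\varphi$ vanishes on $C$, the series $\varphi\circ Y(v^j,y)$ contains only negative powers of $y$. So $\Phi(z,y,y+\epsilon)$ has degree at most $7$ in $y$, and its coefficient of $y^7$ is $\psi(z)$. In other words,
\[
(\del_y+\del_w)^7\Phi=7!\,\psi(z).
\]
Hence $(\del_y+\del_w)^8\Phi=0$ and, by symmetry, $(\del_z+\del_w)^8\Phi=0$. Applying $(\del_z+\del_w)^8$ to the displayed equation gives $\del_z^8\psi=0$. Thus $\varphi(a_{(-n)}u)=0$ for $n\geq8$.
\end{proof}

\begin{thm} \label{thm:super}
The finitely generated $V$-modules form a locally finite abelian ribbon category. A module generated by a finite-dimensional $\g[t]$-stable graded subspace $U$ has length at most $\dim U$.
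\end{thm}

\begin{proof}
By Lemma \ref{lem:even}, $V$ is a commutative superalgebra in the category of $C_1$-cofinite $V^{\bar0}$-modules, and its local modules in that category are the finitely generated $V$-modules. By the extension theory of \cite{CKM}, these form a braided monoidal category described by $V$-intertwining operators as in Section \ref{sec:Fusion}, with the usual sign in the braiding. (The relative tensor product is a cokernel, so the ambient category need not be abelian; compare \cite[Sec.~1.2]{MN}.) The arguments of Sections \ref{sec:Fusion} and \ref{sec:Main} now apply with Koszul signs inserted, the solution $s$ being chosen even. Every irreducible module is finitely generated, so the hypothesis of Theorem \ref{thm:ribbon} holds. Finally, a module generated by $U$ has $q\leq\dim U$.
\end{proof}

\subsection{W-algebras}

Irreducible modules of W-algebras are often not $C_1$-cofinite, so a different argument is needed. An irreducible module $Z$ is determined by its top space, which is an irreducible module over Zhu's algebra. The top space of $Z'$ is the dual module with respect to the anti-automorphism induced by
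\[
\theta=e^{L_1}(-1)^{L_0}.
\]
Twisting by an automorphism of $V$ preserves $C_1$-cofiniteness. It is therefore enough to show that $Z'$ is always such a twist of $Z$.

Let $\g$ be a simple Lie algebra and let $\{e,h,f\}$ be an $\mathfrak{sl}(2)$-triple with $f$ even, so that $\frac12\operatorname{ad}h$ defines a $\ZZ$-grading $\g=\bigoplus_j\g_j$. For $k\neq-h^\vee$, the W-algebra $\cW^k(\g,f)$ is the zeroth cohomology of the BRST complex $V^k(\g)\otimes F$, where $F$ is the ghost system of $\g_{>0}$. With the conformal vector attached to this grading, it is $\ZZ$-graded of CFT type, and its simple quotient $\cW_k(\g,f)$ is self-contragredient \cite{AvE}. We need two further known results.
\begin{enumerate}[label=(\alph*)]
\item Zhu's functor commutes with BRST cohomology. The Zhu algebra of $\cW^k(\g,f)$ is thus the finite W-algebra $U(\g,f)=H^0(U(\g)\otimes\mathrm{Cl})$, where $\mathrm{Cl}$ is the Zhu algebra of $F$ \cite{DSK,Ar}.
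\item For an ideal $J\subseteq U(\g)$, let $J_\dagger$ be the ideal $H^0(J\otimes\mathrm{Cl})$ of $U(\g,f)$. For each finite-dimensional irreducible $U(\g,f)$-module $E$, there is a primitive ideal $J$ such that the irreducible modules annihilated by $J_\dagger$ are exactly the twists of $E$ by the centraliser of $\{e,h,f\}$ in the adjoint group. This is due to Losev \cite{Lo1,Lo2}; see \cite{Gi,Ar} for the cohomological description of $J_\dagger$.
\end{enumerate}

\begin{thm} \label{thm:W}
For $f$ even and $k\neq-h^\vee$, the $C_1$-cofinite $\cW_k(\g,f)$-modules form a locally finite abelian ribbon category.
\end{thm}

\begin{proof}
Every automorphism of $\g$ that fixes the triple acts on the BRST complex and preserves its conformal vector, so it acts on $\cW^k(\g,f)$ and on $\cW_k(\g,f)$. Take a Chevalley involution for a Cartan subalgebra containing $h$. It sends the triple to one whose neutral element is $-h$, and this is conjugate to $h$. Composing with an inner automorphism, we obtain an automorphism $\sigma$ that fixes the triple.

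The operator $\theta$ is defined on the BRST complex, where $L_1$ is locally nilpotent. It commutes with the differential and respects the two tensor factors. The anti-automorphism that it induces on $U(\g)$ preserves $\g\oplus\CC$, hence also the derived subalgebra $\g$. Since the currents of $\g_j$ have conformal weight $1-j$, it acts on $\g_j$ as $-(-1)^j$. The map that acts on each $\g_j$ as $(-1)^j$ is an inner automorphism. Up to an inner automorphism, $\theta\sigma$ therefore acts on $U(\g)$ as the Chevalley anti-involution.

This anti-involution preserves every primitive ideal. Indeed, by Duflo's theorem, such an ideal is the annihilator of an irreducible highest weight module, and this module has a non-degenerate contravariant form. By (a), $\theta\sigma$ preserves $J_\dagger$ for every primitive $J$.

Let $Z$ be an irreducible module with top space $E$, and choose $J$ as in (b). The top space of the $\sigma$-twist of $Z'$ is then annihilated by $J_\dagger$. By (b), it is a twist of $E$ by an element of the centraliser of the triple. So $Z'$ is a twist of $Z$ by an automorphism, and Theorem \ref{thm:ribbon} applies.
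\end{proof}

\noindent This covers the principal W-algebras of all types. It also covers the subregular W-algebras of $\mathfrak{sl}(n)$ with $n$ even, which are the Feigin--Semikhatov algebras $W^{(2)}_n$ that have integral conformal weights.

\subsection{The singlet algebras and $\cW_\infty$}

\begin{prop} \label{prop:abelian}
Let $V$ be simple and self-contragredient, with commutative Zhu algebra. Suppose that $V$ has an automorphism $\sigma$ and a set of quasiprimary strong generators $w$ satisfying $\sigma(w)=(-1)^{\wt w}w$. Then $\cC$ is a locally finite abelian ribbon category.
\end{prop}

\begin{proof}
The anti-automorphism $\theta\sigma$ fixes the images of the strong generators. These generate the Zhu algebra, which is commutative, so $\theta\sigma$ is the identity. Hence $Z'$ is the $\sigma$-twist of $Z$, for every irreducible module $Z$, and Theorem \ref{thm:ribbon} applies.
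\end{proof}

\begin{cor} \label{cor:Winf}
For all $c,\lambda\in\CC$, the $C_1$-cofinite modules of the simple quotient of $\cW(c,\lambda)$ form a locally finite abelian ribbon category.
\end{cor}

\begin{proof}
By \cite{Lin}, $\cW(c,\lambda)$ is strongly generated by one field of each weight $n\geq2$, it has an automorphism that multiplies this field by $(-1)^n$, and its Zhu algebra is commutative. These properties pass to the simple quotient $V$. Since $V_0=\CC\vac$ and $V_1=0$, the algebra $V$ is self-contragredient, and each $V_n$ is the direct sum of $L_{-1}V_{n-1}$ and its quasiprimary subspace. We may therefore replace the generators by their quasiprimary components and apply Proposition \ref{prop:abelian}.
\end{proof}

\noindent This family contains the Heisenberg cosets of the Feigin--Semikhatov algebras at generic levels \cite{CL}. Proposition \ref{prop:abelian} also applies directly to the cosets $\cM(p)$ of \cite{CRW}. These are strongly generated by the Virasoro field and a primary field of odd weight $2p-1$, whose sign may be reversed by an automorphism, and their Zhu algebras are commutative \cite{Ad}. The ribbon structure found in \cite{CMY1} is thus recovered without computing any fusion rules.

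\end{document}
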